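\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem*{Question}{Question}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exem}[theo]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}

\title[Torsion-free pro-$p$ groups of type $\FP_\infty$]{Torsion-Free Pro-$p$ Groups, Finite Cohomology and Infinite Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

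\begin{document}

\begin{abstract}
Let $p$ be a prime. We construct an explicit torsion-free pro-$p$ group whose mod~$p$ cohomology is finite and nonzero in every degree. Thus a torsion-free pro-$p$ group of type $\FP_\infty$ need not have finite cohomological dimension. This is the pro-$p$ counterpart of the theorem of Brown and Geoghegan on Thompson's group~$F$.

The group is a double HNN extension of its own direct square. We study it through a weighted Zassenhaus filtration whose graded algebra is the right-angled Artin algebra of an infinite graph. As an application, for odd~$p$, we obtain examples that are Galois groups of extensions of~$\Q$ ramified at only five primes, all of them tame.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Context}
Let $p$ be a prime. A pro-$p$ group $P$ is \emph{of type $\FP_\infty$} if the trivial module $\Z_p$ has a resolution by finitely generated free $\Z_p\llbracket P\rrbracket$-modules. Equivalently, $H^n(P,\F_p)$ is finite for every~$n$. Analytic pro-$p$ groups, Demushkin groups and the mild groups of Labute~\cite{Labute} are of this type. Each of them has finite cohomological dimension as soon as it is torsion-free. This leads to a basic question.

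\begin{Question}
Does every torsion-free pro-$p$ group of type $\FP_\infty$ have finite cohomological dimension?
\end{Question}

For discrete groups the answer has been known since 1984. Brown and Geoghegan~\cite{BG} proved that Thompson's group~$F$, which is torsion-free and contains $F\times F$, is of type $\FP_\infty$ and satisfies $H^n(F,\Z F)=0$ for all~$n$. In the other direction, Kropholler~\cite{Kropholler} gave a positive answer for a large class of groups, including all soluble groups. He also asked whether soluble pro-$p$ groups of type $\FP_\infty$ are poly-procyclic \cite[Open Question~6.12.1]{RZ}. A profinite version of Kropholler's theory was developed by Corob Cook~\cite{CorobCook}. The central issue there is the nonvanishing of $H^n(P,\Z_p\llbracket P\rrbracket)$ in some degree.

To our knowledge, the question for general pro-$p$ groups has remained open. The discrete example does not carry over, since the pro-$p$ completion of~$F$ is~$\Z_p^2$. Its construction does not carry over either. Indeed, $F$ is a strictly ascending HNN extension of itself, whereas a closed subgroup of a profinite group is never conjugate to a proper subgroup of itself (compare~\cite{KV}). The recent embedding theorems of \cite{BM,OpenAI} provide many more groups of type~$\FP_\infty$, but they concern discrete groups.

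\subsection*{Statement of the results}
We answer the question in the negative.

\begin{Theorem}\label{main}
For every prime $p$, there is a pro-$p$ group $\GG$ on four generators with the following properties.
\begin{enumerate}
\item The algebra $\F_p\llbracket\GG\rrbracket$ has no zero divisors. In particular, $\GG$ is torsion-free.
\item The group $\GG$ contains $\GG\times\GG$, and has infinite cohomological dimension.
\item The group $\GG$ is of type $\FP_\infty$. More precisely, $1\leq\dim H^n(\GG,\F_p)\leq 40^n$ for all~$n$.
\item We have $H^n(\GG,\F_p\llbracket\GG\rrbracket)=H^n(\GG,\Z_p\llbracket\GG\rrbracket)=0$ for all~$n$.
\end{enumerate}
\end{Theorem}

Groups of this kind also occur in arithmetic. Call a prime number \emph{tame} if it is congruent to~$1$ modulo~$p$. For a finite set $S$ of tame primes, write $\Q_S$ for the maximal pro-$p$ extension of~$\Q$ unramified outside~$S$. Class field theory shows that all quotients of $\Gal(\Q_S/\Q)$ are FAB: their open subgroups have finite abelianization.

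\begin{Theorem}\label{arith}
Let $p$ be odd and let $S_0$ be a finite set of at least three tame primes. One can enlarge $S_0$ by two tame primes to a set $S$ with the following property. Every finite subextension of $\Q_S/\Q$ lies in a Galois subextension $L/\Q$ such that $\Gal(L/\Q)$ is torsion-free, of type $\FP_\infty$, and of infinite cohomological dimension.
\end{Theorem}

The same method gives examples on two generators for every~$p$, see Corollary~\ref{twogen}.

\subsection*{The group and the method}
The group $\GG$ has two endomorphisms $\lambda,\rho$ and two elements $s,t$ such that, for all $g,h\in\GG$,
\begin{equation}\label{relations}
[\lambda(g),\rho(h)]=1,\qquad \lambda(g)^s=\lambda(g)\rho(g),\qquad \rho(g)^t=\rho(g)\lambda^2(g).
\end{equation}
It is universal for these data. Suppose that its homology is finite in degrees below~$n$. Modulo finite subspaces, $H_n(\GG,\F_p)$ is then spanned by the images of $\lambda_*$ and $\rho_*$, while~\eqref{relations} forces $\rho_*=0$ and $\lambda_*^2=0$. Hence $H_n(\GG,\F_p)$ is finite. Conjugating a homomorphism to its product with a commuting one, and then applying the K\"unneth formula inductively, is a device that goes back to Mather~\cite{Mather} and to Baumslag, Dyer and Heller~\cite{BDH}.

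For pro-$p$ groups, the difficulty is that conjugacy relations can make a group collapse. We exclude this by giving $s$ and $t$ weight~$1$, and letting $\lambda$ and $\rho$ multiply weights by~$3$ and~$5$. Since
\[
3+1<5\qquad\text{and}\qquad 5+1<3^2,
\]
the initial forms of the defining relations are commutators of generators. Weighted filtrations were used to prove mildness by Labute~\cite{Labute} and Forr\'e~\cite{Forre}. Feuerpfeil, Hamza and Lim~\cite{FHL} choose weights that turn a presentation into that of a right-angled Artin algebra, for a finite bipartite graph. We apply this technique to an infinite graph with cliques of all sizes. Mildness is not available there, and an induction on the weight takes its place.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains the algebraic tools, including a criterion for identifying a graded group algebra. Section~\ref{sec:group} defines $\GG$ and computes its graded algebra. Section~\ref{sec:homology} treats the homology of~$\GG$ and completes the proof of Theorem~\ref{main}. Section~\ref{sec:galois} proves Theorem~\ref{arith} and ends with a numerical example.

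\section{Preliminaries on filtered groups and algebras}\label{sec:prelim}

Subgroups are closed, modules over completed group algebras are compact, and their tensor products are completed. We use \cite{RZ} as a general reference. For a pro-$p$ group~$P$, we put $\Lambda(P)=\F_p\llbracket P\rrbracket$, we write $I(P)$ for the augmentation ideal, and we abbreviate $H_n(P,\F_p)$ to $H_n(P)$. With $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$, we have
\begin{equation}\label{commutator}
(a-1)(b-1)-(b-1)(a-1)=ba\,([a,b]-1).
\end{equation}

\subsection{Weighted filtrations}
A \emph{weighted set} is a set $\bX$ with a map $e\colon\bX\to\Z_{>0}$ whose fibers are finite. Let $F(\bX)$ be the free pro-$p$ group with basis $\bX$ converging to~$1$. The Magnus isomorphism identifies $\Lambda(F(\bX))$ with the algebra of all noncommutative series in the variables $X_x=x-1$. We give $X_x$ the weight~$e(x)$. The \emph{initial form} of a nontrivial $r\in F(\bX)$ is the component of least weight of $r-1$.

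Suppose that $P$ is a quotient of $F(\bX)$, and let $\Lambda=\Lambda(P)$. Denote by $\Lambda_n$ the closed span of the images of the monomials of weight at least~$n$. Only finitely many monomials have smaller weight. So the $\Lambda_n$ are open ideals, they form a basis of neighborhoods of~$0$, and $\Lambda_1=I(P)$. The algebra $\gr\Lambda=\bigoplus_n\Lambda_n/\Lambda_{n+1}$ is generated by the classes of the $X_x$, taken in degree~$e(x)$. A superscript $(m)$ on a filtered or graded algebra means that all weights have been multiplied by~$m$.

All graded algebras below are connected and finite-dimensional in each degree. We write $C(T)$ for the Hilbert series of such an algebra~$C$. For a series $\sum_j a_jT^j$ and a filtered module~$M$, we set
\[
\Big[\sum_j a_jT^j\Big]_n=a_0+\dots+a_n,\qquad \ell_n(M)=\dim M/M_{n+1}.
\]

\subsection{Right-angled Artin algebras and combinatorially free families}\label{ssec:raa}
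Let $\Gamma$ be a graph whose vertices form a weighted set~$\bX$. Its \emph{right-angled Artin algebra} $\E(\Gamma)$ has generators $X_x$, for $x\in\bX$, and relations $X_xX_y=X_yX_x$, for the edges $\{x,y\}$. It is the enveloping algebra of the Lie algebra with the same presentation. By the Poincar\'e--Birkhoff--Witt theorem, an enveloping algebra has no zero divisors and is free over the enveloping algebra of any subalgebra. A full subgraph $\Gamma'$ defines a retract of the Lie algebra. Hence $\E(\Gamma')\subseteq\E(\Gamma)$, and $\E(\Gamma)$ is a free graded $\E(\Gamma')$-module. The formula of Cartier and Foata~\cite{CF} reads
\begin{equation}\label{clique}
\frac1{\E(\Gamma)(T)}=\sum_{\sigma}(-1)^{|\sigma|}\,T^{\sum_{x\in\sigma}e(x)},
\end{equation}
where $\sigma$ runs over the finite cliques, including the empty one. Each coefficient involves only finitely many vertices, so $\Gamma$ may be infinite.

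Now let $\bY$ be a finite, totally ordered weighted set, and order the monomials of each weight lexicographically. A family of monomials is \emph{combinatorially free} if no member is a subword of another, and no nonempty proper prefix of a member is a proper suffix of a member. We need the following theorem of Anick \cite[\S\S2--3]{Anick}, see also~\cite{Forre}. Let $f_1,\dots,f_k$ be homogeneous polynomials of weights $n_1,\dots,n_k$ whose largest monomials form a combinatorially free family. Then the quotient $A$ of the free algebra on $\bY$ by the~$f_i$ satisfies
\begin{equation}\label{anick}
\frac1{A(T)}=1-\sum_{y\in\bY}T^{e(y)}+\sum_{i=1}^kT^{n_i}.
\end{equation}

\subsection{Identifying a graded group algebra}
Fix a quotient $P$ of $F(\bX)$, put $\Lambda=\Lambda(P)$, and let
\[
\pi\colon C\twoheadrightarrow\gr\Lambda
\]
be an epimorphism of graded algebras. We want to prove that $\pi$ is bijective, one degree at a time.

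Let $H$ be a second pro-$p$ group with weighted generators, and let $H\to P$ be a homomorphism that respects the filtrations of the group algebras. It is not assumed to be injective. We filter
\[
J(H)=\Lambda\otimes_{\Lambda(H)}I(H)
\]
by letting $J(H)_j$ be the sum of the images of $\Lambda_a\otimes\Lambda(H)_b$, for $a\geq0$, $b\geq1$ and $a+b\geq j$. These submodules are open and intersect in~$0$. The point of the next lemma is that $\ell_n(J(H))$ depends on $\gr\Lambda$ only in degrees less than~$n$.

\begin{lemm}\label{count}
Let $D\subseteq C$ be a graded subalgebra over which $C$ is free as a right module. Let $\pi'\colon D\twoheadrightarrow\gr\Lambda(H)$ be a graded epimorphism whose composite with $\gr\Lambda(H)\to\gr\Lambda$ is $\pi|_D$. If $\pi$ is bijective in degrees $<n$ and $\pi'$ is bijective in degrees $\leq n$, then
\[
\ell_n(J(H))=\big[C(T)-C(T)/D(T)\big]_n.
\]
\end{lemm}

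\begin{proof}
Choose a homogeneous basis $(c_i)$ of $C$ over~$D$, and let $d_i$ be the degree of~$c_i$. Then $\sum_iT^{d_i}=C(T)/D(T)$. Consider the free right module $\Phi=\prod_i\varepsilon_i\Lambda(H)$, with $\varepsilon_i$ of weight~$d_i$. Define $\kappa\colon\Phi\to\Lambda$ by sending $\varepsilon_i$ to a lift of $\pi(c_i)$ in~$\Lambda_{d_i}$.

The map $\pi$ factors as $C\twoheadrightarrow\gr\Phi\to\gr\Lambda$. So $\gr\kappa$ is surjective, and it is injective in degrees~$<n$. By completeness, $\kappa(\Phi_j)=\Lambda_j$ for all~$j$. Moreover $\ker\kappa\subseteq\Phi_n$.

Tensoring with $I(H)$ gives a surjection $\prod_i\varepsilon_iI(H)\to J(H)$, which is surjective on every step of the filtration. Its kernel is the closed span of $(\ker\kappa)\,I(H)$, and this lies in step~$n+1$. Hence the source and the target have the same~$\ell_n$. By the hypothesis on~$\pi'$, this number is $\big[(\sum_iT^{d_i})(D(T)-1)\big]_n$.
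\end{proof}

\begin{prop}\label{lifting}
Let $N\xrightarrow{f}M\xrightarrow{\partial}I(P)\to0$ be an exact sequence of $\Lambda$-modules. Suppose that $M$ and $N$ are filtered by open submodules intersecting in~$0$, and that $f(N_j)\subseteq M_j$ and $\partial(M_j)=\Lambda_j$ for all $j\geq1$. Suppose also that
\begin{equation}\label{euler}
\ell_n(M)-\ell_n(N)=[C(T)-1]_n
\end{equation}
for every $n\geq1$ such that $\pi$ is bijective in degrees~$<n$. Then $\pi$ is an isomorphism and $f$ is injective.
\end{prop}

\begin{proof}
The map $\pi$ is bijective in degree~$0$. Assume that it is so in degrees~$<n$. Since $\partial(M_{n+1})=\Lambda_{n+1}$, the sequence
\[
N/N_{n+1}\longrightarrow M/M_{n+1}\longrightarrow I(P)/\Lambda_{n+1}\longrightarrow0
\]
is exact. Using the surjectivity of $\pi$ for the first inequality, we get
\[
[C(T)-1]_n\ \geq\ \dim I(P)/\Lambda_{n+1}\ \geq\ \ell_n(M)-\ell_n(N)\ =\ [C(T)-1]_n.
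\]
Both inequalities are therefore equalities. The first says that $\pi$ is bijective in degree~$n$, which completes the induction. The second says that $\ker f\subseteq N_{n+1}$. As this holds for every~$n$, the map $f$ is injective.
\end{proof}

\begin{rema}\label{derivations}
Exactness of $N\to M\to I(P)\to0$ can be tested by applying $\mathrm{Hom}_\Lambda(-,V)$ for finite modules~$V$. The spaces $\mathrm{Hom}_\Lambda(I(P),V)$ and $\mathrm{Hom}_\Lambda(J(H),V)$ consist of the continuous derivations $P\to V$ and $H\to V$ respectively. A derivation of $P$ is the same as a section of the pro-$p$ group $V\rtimes P$ over~$P$. So it can be specified by means of any presentation of~$P$.
\end{rema}

\section{The group $\GG$ and its graded algebra}\label{sec:group}

\subsection{The presentation}
Let $\Omega$ be the free monoid on the letters $\lambda,\rho$. For a word $w$ with $i$ letters $\lambda$ and $j$ letters~$\rho$, put $|w|=3^i5^j$. We consider the weighted set
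\[
\bX=\{s_w,\ t_w\mid w\in\Omega\},\qquad e(s_w)=e(t_w)=|w|,
\]
and write $s,t$ for the generators indexed by the empty word. Below, $x$ and $y$ stand for either of the symbols $s,t$. The monoid $\Omega$ acts on $F(\bX)$ by the continuous endomorphisms $w(x_u)=x_{wu}$.

Let $R$ be the closed normal subgroup generated by the relators expressing~\eqref{relations}, for all $g,h\in F(\bX)$, together with all their images under~$\Omega$. We define
\[
\GG=F(\bX)/R.
\]
The subgroup $R$ is stable under~$\Omega$. Hence $\lambda$ and $\rho$ induce endomorphisms of~$\GG$, and \eqref{relations} holds in~$\GG$.

Put $B=\GG\times\GG$. By the first relation in~\eqref{relations}, there is a homomorphism
\[
\iota\colon B\to\GG,\qquad \iota(g,h)=\lambda(g)\rho(h).
\]
For $z\in\{s,t\}$, define homomorphisms $\alpha_z,\beta_z\colon\GG\to B$ by
\[
\alpha_s(g)=(g,1),\quad\beta_s(g)=(g,g),\qquad \alpha_t(g)=(1,g),\quad\beta_t(g)=(\lambda(g),g).
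\]
The other two relations in~\eqref{relations} say that $\iota\alpha_z(g)^z=\iota\beta_z(g)$.

\begin{lemm}\label{hnn}
Let $\GG'$ be the quotient of the free pro-$p$ product $B\amalg F(\{s,t\})$ by the relations $\alpha_z(g)^z=\beta_z(g)$, for $g\in\GG$ and $z\in\{s,t\}$. Then the map $\GG'\to\GG$ given by $\iota$, $s\mapsto s$ and $t\mapsto t$ is an isomorphism.
\end{lemm}

\begin{proof}
Define $\theta\colon F(\bX)\to\GG'$ by $s\mapsto s$, $t\mapsto t$, $x_{\lambda w}\mapsto(x_w,1)$ and $x_{\rho w}\mapsto(1,x_w)$. These images converge to~$1$, so $\theta$ is well defined. For $g\in F(\bX)$, we have $\theta(\lambda(g))=(gR,1)$ and $\theta(\rho(g))=(1,gR)$. Therefore $\theta$ kills the relators~\eqref{relations}. It also kills $\lambda(R)$ and $\rho(R)$, which contain the images of these relators under all nonempty words. So $\theta$ factors through~$\GG$. The two maps are inverse to each other on generators.
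\end{proof}

At this stage, we do not know that $\iota$ is injective.

\subsection{The graph}
Let $\Gamma$ be the graph on $\bX$ with edges
\[
\{x_{w\lambda u},y_{w\rho v}\},\qquad\{s_w,x_{w\lambda u}\},\qquad\{t_w,x_{w\rho u}\}\qquad(u,v,w\in\Omega).
\]
It has a simple recursive description. The full subgraphs on $\lambda\bX$ and $\rho\bX$ are copies of~$\Gamma$, and every vertex of the first is joined to every vertex of the second. The set of neighbors of $s$ is~$\lambda\bX$, and that of $t$ is~$\rho\bX$.

Put $C=\E(\Gamma)$ and $q(T)=1/C(T)$. The subalgebras of $C$ attached to $\lambda\bX$, $\rho\bX$ and $\lambda\bX\cup\rho\bX$ are $C^{(3)}$, $C^{(5)}$ and $C^{(3)}\otimes C^{(5)}$. A clique contains at most one of $s$ and~$t$. Sorting the cliques accordingly in~\eqref{clique} gives
\begin{equation}\label{functional}
q(T)=q(T^3)\,q(T^5)-T\,q(T^3)-T\,q(T^5).
\end{equation}
For instance, $q(T)=1-2T-2T^3+2T^4-2T^5+2T^6+4T^8+\cdots$.

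For the rest of this section and in the next one, $\Lambda=\Lambda(\GG)$.

\begin{lemm}\label{initial}
Sending each generator of $C$ to the corresponding class in $\gr\Lambda$ defines an epimorphism $\pi\colon C\to\gr\Lambda$.
\end{lemm}

\begin{proof}
By~\eqref{commutator}, it suffices to check that $[a,b]-1\in\Lambda_{e(a)+e(b)+1}$ for every edge $\{a,b\}$. In~$\GG$ we have
\[
[x_{w\lambda u},y_{w\rho v}]=1,\qquad[x_{w\lambda u},s_w]=x_{w\rho u},\qquad[x_{w\rho u},t_w]=x_{w\lambda\lambda u}.
\]
The claim follows from $5|w||u|>3|w||u|+|w|$ and $9|w||u|>5|w||u|+|w|$.
\end{proof}

\subsection{The graded algebra}

\begin{theo}\label{flat}
The map $\pi\colon\E(\Gamma)\to\gr\Lambda(\GG)$ is an isomorphism.
\end{theo}

\begin{proof}
We apply Proposition~\ref{lifting} to the presentation of Lemma~\ref{hnn}.

\emph{The filtrations.} For $a\in\bX$, give the generators $(a,1)$ and $(1,a)$ of $B$ the weights $3e(a)$ and~$5e(a)$. Then $\Lambda(B)=\Lambda^{(3)}\otimes\Lambda^{(5)}$ as filtered algebras, and $\iota$ respects the filtrations. Let $E_s$ and $E_t$ be copies of~$\GG$ with weights multiplied by $3$ and $5$ respectively. Then $\alpha_z\colon E_z\to B$ respects the filtrations too.

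For $a\in\bX$, the element $\alpha_z(a)^{-1}\beta_z(a)$ is a generator of~$B$. Its weight is $5e(a)$ if $z=s$ and $9e(a)$ if $z=t$. In both cases this exceeds the weight of $a$ in~$E_z$. Replacing $\alpha_z$ by $\beta_z$ in one factor of a monomial at a time, we deduce that
\begin{equation}\label{congruent}
(\alpha_z-\beta_z)\big(\Lambda(E_z)_j\big)\subseteq\Lambda(B)_{j+1}\qquad(j\geq1).
\end{equation}

\emph{The exact sequence.} Form $J(B)$ using~$\iota$, and $J(E_z)$ using~$\iota\alpha_z$. Set
\[
M=J(B)\oplus\Lambda\varepsilon_s\oplus\Lambda\varepsilon_t,\qquad N=J(E_s)\oplus J(E_t).
\]
Here $\varepsilon_s$ and $\varepsilon_t$ have weight~$1$, and the filtration of $N$ is shifted: $N_{j+1}=J(E_s)_j\oplus J(E_t)_j$. Define $\partial\colon M\to I(\GG)$ by $\partial(1\otimes u)=\iota(u)$ and $\partial(\varepsilon_z)=z-1$. Define $f\colon N\to M$ by
\[
f(1\otimes u)=1\otimes\alpha_z(u)-z\otimes\beta_z(u)+\iota\alpha_z(u)\,\varepsilon_z\qquad(u\in I(E_z)).
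\]
The identity $\iota\alpha_z(v)\,z=z\,\iota\beta_z(v)$, valid for all $v\in\Lambda(E_z)$, shows that $f$ is well defined and that $\partial f=0$.

A homomorphism from $M$ to a finite module $V$ consists of a derivation $\delta\colon B\to V$ and two elements $v_s,v_t\in V$. It vanishes on $f(N)$ if and only if
\[
\delta(\alpha_z(g))+\iota\alpha_z(g)\,v_z=v_z+z\,\delta(\beta_z(g))\qquad(g\in\GG,\ z\in\{s,t\}).
\]
This says that the derivation extending $\delta$ by $z\mapsto v_z$ respects the relations $\alpha_z(g)\,z=z\,\beta_z(g)$. By Lemma~\ref{hnn} and Remark~\ref{derivations}, the sequence
\begin{equation}\label{sequence}
N\xrightarrow{\ f\ }M\xrightarrow{\ \partial\ }I(\GG)\longrightarrow0
\end{equation}
is exact.

\emph{Compatibility with the filtrations.} Every element of $\bX$ other than $s,t$ is the image of a generator of $B$ of the same weight. Splitting off the last letter of each monomial, we see that $\partial(M_j)=\Lambda_j$ for $j\geq1$. Next, we can write
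\[
f(1\otimes u)=1\otimes(\alpha_z-\beta_z)(u)-(z-1)\otimes\beta_z(u)+\iota\alpha_z(u)\,\varepsilon_z.
\]
If $u\in\Lambda(E_z)_j$, then all three terms lie in $M_{j+1}$, by~\eqref{congruent}. So $f$ respects the filtrations.

\emph{The count.} Let $n\geq1$, and assume that $\pi$ is bijective in degrees~$<n$. Since $n/3<n$, the induced epimorphisms
\[
C^{(3)}\to\gr\Lambda(E_s),\qquad C^{(5)}\to\gr\Lambda(E_t),\qquad C^{(3)}\otimes C^{(5)}\to\gr\Lambda(B)
\]
are bijective in degrees~$\leq n$. We apply Lemma~\ref{count} to $J(B)$ with the index~$n$, and to $J(E_z)$ with the index~$n-1$. As $\ell_n(\Lambda\varepsilon_z)=\dim\Lambda/\Lambda_n=[T\,C(T)]_n$, we obtain
\begin{align*}
\ell_n(M)&=\big[C(T)\big(1-q(T^3)q(T^5)+2T\big)\big]_n,\\
\ell_n(N)&=\big[C(T)\big(2T-Tq(T^3)-Tq(T^5)\big)\big]_n.
\end{align*}
By~\eqref{functional}, the difference is $[C(T)(1-q(T))]_n=[C(T)-1]_n$. This is~\eqref{euler}, and Proposition~\ref{lifting} applies.
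\end{proof}

We deduce parts (1) and (2) of Theorem~\ref{main}.

\begin{coro}\label{domain}
The algebra $\Lambda(\GG)$ has no zero divisors, the group $\GG$ is nontrivial and torsion-free, and $\iota\colon\GG\times\GG\to\GG$ is injective. The cohomological dimension of $\GG$ is infinite.
\end{coro}

\begin{proof}
The algebra $\gr\Lambda\simeq\E(\Gamma)$ has no zero divisors, so neither does~$\Lambda$. Since $g^p=1$ implies $(g-1)^p=0$, the group $\GG$ is torsion-free. It is nontrivial because $X_s\neq0$ in~$\E(\Gamma)$. The map $\gr\iota$ is the inclusion $C^{(3)}\otimes C^{(5)}\subseteq C$, so $\iota$ is injective on $\Lambda(B)$, and hence on~$B$. By iteration, $\GG$ contains $\GG^k$, and therefore~$\Z_p^k$, for every~$k$.
\end{proof}

\section{Homology of $\GG$}\label{sec:homology}

We now regard $B$ as a subgroup of~$\GG$, and identify $E_s$ and $E_t$ with its two factors $\lambda(\GG)$ and~$\rho(\GG)$. Dividing~\eqref{sequence} by the summand $J(B)$ of~$M$ gives
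\[
I(\GG)/\Lambda I(B)\simeq\Lambda/\Lambda I(E_s)\oplus\Lambda/\Lambda I(E_t),
\]
where the left ideals are taken to be closed. In other words, there is an exact sequence
\begin{equation}\label{tree}
0\longrightarrow\F_p\llbracket\GG/E_s\rrbracket\oplus\F_p\llbracket\GG/E_t\rrbracket\longrightarrow\F_p\llbracket\GG/B\rrbracket\longrightarrow\F_p\longrightarrow0.
\end{equation}

\subsection{Trivial coefficients}

\begin{theo}\label{finite}
The numbers $b_n=\dim H_n(\GG)$ are finite. For $n\geq1$, they satisfy
\begin{equation}\label{recursion}
b_n\leq4\,b_{n-1}+2\sum_{0<i<n}b_i\,b_{n-i}.
\end{equation}
\end{theo}

\begin{proof}
Let $n\geq1$, and assume that $b_0,\dots,b_{n-1}$ are finite. Write $H=H_n(\GG)$. The K\"unneth formula gives
\[
H_n(B)=(H\otimes1)\oplus(1\otimes H)\oplus\bigoplus_{0<i<n}H_i(\GG)\otimes H_{n-i}(\GG).
\]
Let $W\subseteq H$ be the image of the last sum under~$\iota_*$. Then $\dim W\leq\sum_{0<i<n}b_ib_{n-i}$, and the image of $\iota_*$ is $\lambda_*H+\rho_*H+W$.

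By Shapiro's lemma, \eqref{tree} yields an exact sequence
\[
H_n(B)\xrightarrow{\ \iota_*\ }H\longrightarrow H_{n-1}(E_s)\oplus H_{n-1}(E_t).
\]
Since $E_s\simeq E_t\simeq\GG$, there is a subspace $V\subseteq H$ of dimension at most $2b_{n-1}$ such that
\begin{equation}\label{span}
H=\lambda_*H+\rho_*H+W+V.
\end{equation}

Let $\varphi,\psi$ be endomorphisms of~$\GG$, and let $c\in H$. Projecting to the two factors of~$B$ shows that the first two K\"unneth components of $(\varphi,\psi)_*c$ are $\varphi_*c\otimes1$ and $1\otimes\psi_*c$. Hence
\[
\iota_*(\varphi,\psi)_*c\equiv\lambda_*\varphi_*c+\rho_*\psi_*c\pmod W.
\]
The homomorphisms $\iota\alpha_z$ and $\iota\beta_z$ differ by an inner automorphism of~$\GG$, so they agree on homology. For $z=s$ and $z=t$, this gives respectively
\[
\lambda_*c\equiv\lambda_*c+\rho_*c\qquad\text{and}\qquad\rho_*c\equiv\lambda_*^2c+\rho_*c\pmod W.
\]
Thus $\rho_*H\subseteq W$ and $\lambda_*^2H\subseteq W$.

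Now \eqref{span} becomes $H=\lambda_*H+(W+V)$. Substituting this equality into itself, we find
\[
H=\lambda_*^2H+\lambda_*(W+V)+(W+V)=\lambda_*(W+V)+(W+V).
\]
So $\dim H\leq2\dim(W+V)$, which proves~\eqref{recursion}.
\end{proof}

Part (3) of Theorem~\ref{main} follows. Indeed, put $\Sigma_k=\sum_{n=1}^kb_n40^{-n}$. By~\eqref{recursion},
\[
\Sigma_k\leq\tfrac1{10}(1+\Sigma_{k-1})+2\Sigma_{k-1}^2.
\]
Starting from $\Sigma_0=0$, induction gives $\Sigma_k\leq1/5$, so $b_n\leq40^n$. Also $b_n\geq1$, because a pro-$p$ group $P$ with $H^n(P,\F_p)=0$ has cohomological dimension less than~$n$.

\begin{rema}\label{generators}
Modulo the Frattini subgroup of $F(\bX)$, the relations of $\GG$ kill exactly the generators whose index contains $\rho$ or~$\lambda\lambda$. So $s,t,s_\lambda,t_\lambda$ is a minimal generating set of~$\GG$. By~\eqref{recursion}, the group $\GG$ has a presentation on these generators with at most $48$ relations. On the other hand, the algebra $\gr\Lambda$ is not finitely generated. The finiteness of the homology comes from the terms of higher weight in~\eqref{relations}.
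\end{rema}

\subsection{Coefficients in the group algebra}

\begin{prop}
For all $n\geq0$, we have $H^n(\GG,\Lambda)=0$ and $H^n(\GG,\Z_p\llbracket\GG\rrbracket)=0$.
\end{prop}

\begin{proof}
By Theorem~\ref{finite}, the module $\F_p$ has a resolution by finitely generated free $\Lambda$-modules. Its tensor square is such a resolution over~$\Lambda(B)$. Hence
\[
H^n(B,\Lambda(B))\simeq\bigoplus_{i+j=n}H^i(\GG,\Lambda)\otimes H^j(\GG,\Lambda).
\]
For a subgroup $E$ of~$\GG$, the $\Lambda(E)$-module $\Lambda$ is a product of copies of~$\Lambda(E)$. So $H^i(E,\Lambda(E))=0$ implies $H^i(E,\Lambda)=0$.

We have $H^0(\GG,\Lambda)=0$, since $s-1$ is not a zero divisor. Let $n\geq1$, and assume that $H^i(\GG,\Lambda)=0$ for $i<n$. Then $H^n(B,\Lambda)=0$ and $H^{n-1}(E_z,\Lambda)=0$. The exact sequence
\[
H^{n-1}(E_s,\Lambda)\oplus H^{n-1}(E_t,\Lambda)\longrightarrow H^n(\GG,\Lambda)\longrightarrow H^n(B,\Lambda),
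\]
which comes from~\eqref{tree}, gives $H^n(\GG,\Lambda)=0$.

It follows that multiplication by $p$ is bijective on the abelian pro-$p$ group $H^n(\GG,\Z_p\llbracket\GG\rrbracket)$. So this group is zero as well.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Realization as tame Galois groups}\label{sec:galois}

\subsection{Quotients of mild groups}
Let $\Delta$ be a graph on a finite weighted set~$(\bY,e)$. In the terminology of~\cite{FHL}, a \emph{$(\bY,e)$-RAAG} for $\Delta$ is a quotient of $F(\bY)$ by relators $r_{ab}$, one for each edge $\{a,b\}$, such that the initial form of $r_{ab}$ is a nonzero multiple of $X_aX_b-X_bX_a$. We insert $\GG$ into a quotient of such a group by equating its generators with long commutators. This is in the spirit of the construction of Rips~\cite{Rips}, with combinatorial freeness in place of small cancellation.

\begin{theo}\label{quotient}
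Let $Q$ be a $(\bY,e)$-RAAG for a bipartite graph with parts $\bY_1$ and~$\bY_2$. Assume that some $u\in\bY_1$ and $v\in\bY_2$ are not adjacent. Then every open normal subgroup $O$ of $Q$ contains a normal subgroup $K$ of $Q$ such that $P=Q/K$ is torsion-free, is of type $\FP_\infty$, and contains~$\GG$.
\end{theo}

\begin{proof}
\emph{The new relators.} In $F(\bY)$, put
\[
c_0=[[u,v],v],\qquad c_{k+1}=[[u,v],c_k],\qquad w_k=[u,c_k].
\]
Order $\bY$ so that the elements of $\bY_1$ are larger than those of~$\bY_2$. By~\eqref{commutator} and induction on~$k$, the initial forms of $c_k$ and $w_k$ are the corresponding Lie brackets in $X_u,X_v$. Their largest monomials are respectively
\[
(X_uX_v)^{k+1}X_v\qquad\text{and}\qquad\mu_k=X_u(X_uX_v)^{k+1}X_v.
\]
The largest monomial of the initial form of $r_{ab}$, for $a\in\bY_1$ and $b\in\bY_2$, is~$X_aX_b$.

The $\mu_k$ and these edge monomials form a combinatorially free family. Indeed, all of them begin in $\bY_1$ and end in~$\bY_2$, so there is no overlap of length one. The subword $X_uX_u$ occurs in $\mu_k$ only at the beginning, and $X_vX_v$ only at the end. This excludes longer overlaps and inclusions among the~$\mu_k$. Finally, $\mu_k$ contains no edge monomial, because $\{u,v\}$ is not an edge.

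The $w_k$ tend to~$1$. Choose four of them whose images lie in~$O$, and call them $g_1,\dots,g_4$. Let $h_1,\dots,h_4$ be the generators of $\GG$ from Remark~\ref{generators}. We define $P$ as the quotient of $Q\amalg\GG$ by the relations $g_j=h_j$. The map $Q\to P$ is surjective. Its kernel $K$ lies in~$O$, since $Q\to Q/O$ extends to a homomorphism on $P$ that is trivial on~$\GG$.

\emph{The graded algebra.} Let $\mathcal R$ consist of the $r_{ab}$ and the~$g_j$. For $r\in\mathcal R$, let $n_r$ be the weight of its initial form. Let $A$ be the quotient of the free algebra on $\bY$ by these initial forms. Its Hilbert series is given by~\eqref{anick}.

Fix an integer $m$ larger than all the~$n_r$. We filter $\Lambda=\Lambda(P)$ by means of the generating set $\bY\sqcup\bX$, with the weights of $\bX$ multiplied by~$m$. Since $g_j-1=h_j-1\in\Lambda_m$, the initial forms of all elements of $\mathcal R$ vanish in~$\gr\Lambda$. Put $D=\E(\Gamma)^{(m)}$, which is $\gr\Lambda(\GG)^{(m)}$ by Theorem~\ref{flat}, and let $C=A*D$ be the free product of algebras. We get an epimorphism $\pi\colon C\to\gr\Lambda$. The algebra $C$ is the enveloping algebra of a free product of Lie algebras. So it has no zero divisors and is free over~$D$. Counting alternating words gives
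\[
1/C(T)=1/A(T)+1/D(T)-1.
\]

Now consider the modules
\[
M=J(\GG)\oplus\bigoplus_{y\in\bY}\Lambda\varepsilon_y,\qquad N=\bigoplus_{r\in\mathcal R}\Lambda\eta_r,
\]
where $\varepsilon_y$ has weight $e(y)$ and $\eta_r$ has weight~$n_r$. Let $\partial\colon M\to I(P)$ be the natural map on~$J(\GG)$, with $\partial(\varepsilon_y)=y-1$. In $\Lambda(F(\bY))$, write $r-1=\sum_y\frac{\partial r}{\partial y}\,(y-1)$. The Fox derivative $\frac{\partial r}{\partial y}$ has weight at least $n_r-e(y)$. Define $f\colon N\to M$ by
\[
f(\eta_{r_{ab}})=\sum_y\frac{\partial r_{ab}}{\partial y}\,\varepsilon_y,\qquad f(\eta_{g_j})=\sum_y\frac{\partial g_j}{\partial y}\,\varepsilon_y-1\otimes(h_j-1).
\]
By Remark~\ref{derivations}, the sequence $N\to M\to I(P)\to0$ is exact. We have $f(N_j)\subseteq M_j$ by the choice of~$m$, and $\partial(M_j)=\Lambda_j$ for $j\geq1$ by splitting off last letters. If $\pi$ is bijective in degrees~$<n$, then Lemma~\ref{count} and~\eqref{anick} give
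\begin{align*}
\ell_n(M)-\ell_n(N)&=\Big[C(T)\Big(1-\frac1{D(T)}+\sum_yT^{e(y)}-\sum_rT^{n_r}\Big)\Big]_n\\
&=\Big[C(T)\Big(2-\frac1{D(T)}-\frac1{A(T)}\Big)\Big]_n=[C(T)-1]_n.
\end{align*}
By Proposition~\ref{lifting}, $\gr\Lambda\simeq C$ and $f$ is injective.

\emph{Conclusion.} As in Corollary~\ref{domain}, the group $P$ is torsion-free because $C$ has no zero divisors, and $\GG\to P$ is injective because $D\subseteq C$. Hence $\Lambda$ is free over $\Lambda(\GG)$, and $\mathrm{Tor}_i^\Lambda(\F_p,J(\GG))=H_{i+1}(\GG)$ is finite for all~$i$. The module $N$ and the other summands of $M$ are free of finite rank. The exact sequence $0\to N\to M\to I(P)\to0$ now shows that $H_{i+1}(P)=\mathrm{Tor}_i^\Lambda(\F_p,I(P))$ is finite for all~$i$.
\end{proof}

Taking the graph with two vertices and no edge, we obtain the following.

\begin{coro}\label{twogen}
For every prime~$p$, each finite $p$-group on two generators is a quotient of a torsion-free pro-$p$ group on two generators that is of type $\FP_\infty$ and has infinite cohomological dimension.
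\end{coro}

\subsection{The arithmetic result}
Let $p$ be odd and let $S$ be a finite set of tame primes. By Koch's theorem \cite[\S11.4]{Koch}, the group $\Gal(\Q_S/\Q)$ has a presentation with one generator $\tau_q$ and one relator $r_q$ for each $q\in S$. Writing $X_q=\tau_q-1$, we have
\begin{equation}\label{koch}
r_q-1=\sum_{q'\neq q}\mathrm{lk}(q,q')\,(X_qX_{q'}-X_{q'}X_q)+(\text{monomials of length at least }3).
\end{equation}
The linking number $\mathrm{lk}(q,q')\in\F_p$ is zero exactly when $q$ is a $p$-th power modulo~$q'$. When a new tame prime is added to~$S$, the Chebotarev density theorem allows us to prescribe which of the new linking numbers vanish, see \cite[\S6]{Labute} or \cite[\S2.3]{FHL}.

\begin{proof}[Proof of Theorem~\ref{arith}]
Write $S_0=\{q_1,\dots,q_d\}$, with $d\geq3$. We use the linking pattern of \cite[\S3]{FHL}. That is, we choose two further tame primes $a_1,a_2$ such that the nonzero linking numbers involving $a_1$ or $a_2$ are exactly
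\[
\mathrm{lk}(q_i,a_1)\ \ (1\leq i<d),\qquad\mathrm{lk}(q_d,a_2),\qquad\mathrm{lk}(a_1,q_d),\qquad\mathrm{lk}(a_2,q_1).
\]
Put $S=S_0\cup\{a_1,a_2\}$. Give weight $4$ to the $q_i$, and weight $3$ to $a_1$ and~$a_2$.

In~\eqref{koch}, the monomials of length at least $3$ have weight at least~$9$. The brackets between two primes of $S_0$ have weight~$8$, and no bracket between $a_1$ and $a_2$ occurs. Each relator contains exactly one bracket of weight~$7$. Therefore $\Gal(\Q_S/\Q)$ is an $(S,e)$-RAAG for the bipartite graph with the $d+2$ edges
\[
\{q_i,a_1\}\ \ (1\leq i\leq d),\qquad\{q_1,a_2\},\qquad\{q_d,a_2\}.
\]
As $d\geq3$, the vertices $q_2$ and $a_2$ are not adjacent.

Given a finite subextension of $\Q_S/\Q$, let $O$ be the open normal subgroup that fixes its Galois closure. We take for $L$ the fixed field of the subgroup $K$ given by Theorem~\ref{quotient}. The group $\Gal(L/\Q)$ is torsion-free and of type~$\FP_\infty$. It contains~$\GG$, so its cohomological dimension is infinite.
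\end{proof}

\begin{exem}
Let $p=3$ and $S_0=\{7,13,19,37\}$. According to the computation in \cite[\S5.1]{FHL}, the primes $a_1=10639$ and $a_2=826093$ realize the above linking pattern. So $\Q$ has a pro-$3$ extension, unramified outside these six primes, whose Galois group is torsion-free and has finite nonzero mod~$3$ cohomology in every degree.
\end{exem}

\end{document}
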